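\documentclass[a4paper,10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Fractional Calder\'on problem for time-dependent metrics]{Fractional anisotropic Calder\'on problem with external data: time-dependent metrics and non-self-adjoint systems}
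\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the partial exterior Dirichlet--to--Neumann map of $(\p_t-\Delta_{g(t)})^\alpha$ determines a smooth time-dependent Riemannian metric up to a diffeomorphism. More generally, we treat $(\p_t+P(t))^\alpha$ and the stationary operator $P^\alpha$, where $P$ is a system of Laplace type on a complete manifold. The manifold, the operator, the domain and an additive potential are determined up to the natural gauge. No symmetry, analyticity or geometric control is assumed. The main step shows that a parabolic operator with time-dependent coefficients is determined by its heat kernel on any open set.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

In the anisotropic Calder\'on problem one observes solutions of an equation outside a region and seeks the Riemannian metric inside it, up to a change of variables. For $(-\Delta_g)^\alpha$ with exterior measurements, this problem was solved by Feizmohammadi, Ghosh, Krupchyk, R\"uland, Sj\"ostrand and Uhlmann \cite[Theorem 1.1]{FGKRSU}. Their theorem concerns smooth metrics on $\R^n$ that are Euclidean near infinity and known in the whole exterior. The proof recovers the heat kernel, passes to the wave equation, and ends with the boundary control method. The last two steps require an operator that is independent of time and self-adjoint.

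Our aim is to remove both restrictions. Let $(M,g_0)$ be a complete connected Riemannian manifold of dimension $n\ge1$ without boundary. Let $V$ be a Hermitian bundle over $M$ with a metric connection $\nabla$, and let $0<T<\infty$. We consider
\begin{equation}\label{eq_P}
P(t)=\nabla^*\mathsf A\nabla+\mathsf B\nabla+\mathsf C .
\end{equation}
Here $\mathsf A$ is a real, symmetric, uniformly positive endomorphism of $T^*M$, while $\mathsf B:T^*M\otimes V\to V$ and $\mathsf C:V\to V$ are arbitrary. All three are smooth and bounded on $[0,T]\times M$. The principal symbol of $P(t)$ is $|\xi|^2_{g(t)}\mathrm{Id}$ for a complete metric $g(t)$. Every smooth family of Laplace type operators has this form if $M$ is closed, or if $M=\R^n$ and $P(t)=-\Delta$ outside a compact set. We treat two cases together.
\begin{itemize}
\item[(T)] The time-dependent case: $\cH=\p_t+P(t)$, with zero initial condition. For $W\subset M$ we write $\wh W=(0,T)\times W$.
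\item[(S)] The stationary case: $\cH=P$ is independent of $t$ and $\re(Pu,u)_{L^2}\ge0$. We write $\wh W=W$.
\end{itemize}
In both cases $-\cH$ generates a bounded semigroup on $L^2(\wh M;V)$, so that $\cH^\alpha$ is defined for $\alpha\in(0,1)$.

Let $\Omega\Subset M$ be any open set, let $q\in L^\infty(\wh\Omega;\operatorname{End}V)$, and let $W_1,W_2\subset\Omega_e:=M\setminus\overline\Omega$ be open and nonempty. For $f\in C_0^\infty(\wh W_1;V)$ consider the problem
\begin{equation}\label{eq_ext}
(\cH^\alpha+q)u=0\quad\text{in }\wh\Omega,\qquad u=f\quad\text{in }\wh M\setminus\wh\Omega .
\end{equation}
In case (S) we assume, as usual, that $0$ is not a Dirichlet eigenvalue. Then \eqref{eq_ext} has a unique energy solution $u^f$, see Section \ref{sec_prelim}. The partial exterior Dirichlet--to--Neumann map is
\[
\Lambda^{W_1,W_2}f=(\cH^\alpha u^f)|_{\wh W_2}.
\]

A \emph{gauge transformation} is a smooth family of bundle isomorphisms $\Psi_t:V_1\to V_2$ covering diffeomorphisms $\Phi_t:M_1\to M_2$, $0<t<T$. In case (S) it is required to be independent of $t$. It acts by $(\Psi^*u)(t,x)=\Psi_t^{-1}u(t,\Phi_t(x))$. If $\Psi^*$ is an isomorphism of the $L^2$ spaces and is the identity over $W_1\cup W_2$, it leaves the data unchanged. Our main result says that gauge transformations are the only ambiguity.

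\begin{thm}\label{thm_main}
Let $\alpha\in(0,1)$, and let $(M_j,V_j,\cH_j,\Omega_j,q_j)$, $j=1,2$, be both of type {\rm(T)} or both of type {\rm(S)}. Suppose that the two manifolds, with their bundles, have in common a connected open set $\cO\supset W_1\cup W_2$ which meets neither $\overline\Omega_1$ nor $\overline\Omega_2$. Assume that $P_1=P_2$ on $\wh\cO$ and
\[
\Lambda_1^{W_1,W_2}=\Lambda_2^{W_1,W_2}.
\]
Then there is a gauge transformation, equal to the identity over $\cO$, such that
\[
\cH_1\Psi^*=\Psi^*\cH_2,\qquad \Phi_t(\overline\Omega_1)=\overline\Omega_2,\qquad q_1\Psi^*=\Psi^*q_2\quad\text{a.e.}
\]
In particular, $g_1(t)=\Phi_t^*g_2(t)$.
\end{thm}

The theorem of \cite{FGKRSU} is case (S) with $M_j=\R^n$, $P_j=-\Delta_{g_j}$, $q_j=0$, $\Omega_1=\Omega_2=\Omega$ and $\cO=\Omega_e$. In the same setting, case (T) gives the following.

\begin{cor}\label{cor_main}
Let $\cH_j=\p_t-\Delta_{g_j(t)}+X_j(t)$, where the metrics $g_j$ and the vector fields $X_j$ are smooth on $[0,T]\times\R^n$, and $\cH_j=\p_t-\Delta$ outside a compact set. Let $\Omega$ be a bounded open set with $\Omega_e$ connected, and let $q_j=0$. Assume that $\cH_1=\cH_2$ on $\wh\Omega_e$ and $\Lambda_1^{W_1,W_2}=\Lambda_2^{W_1,W_2}$. Then there is a smooth family of diffeomorphisms $\Phi_t$ of $\R^n$, fixing $\Omega_e$ pointwise, with
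\[
g_1(t)=\Phi_t^*g_2(t),\qquad X_2\circ\Phi_t=d\Phi_t(X_1)+\p_t\Phi_t,\qquad 0<t<T.
\]
If $X_1=X_2=0$, then $\Phi_t$ does not depend on $t$.
\end{cor}

Indeed, $\Psi^*1$ solves $\cH_1u=0$ and equals $1$ on $\wh\Omega_e$. Hence $\Psi^*1=1$ by unique continuation, and the formulas follow from the chain rule.

We deduce Theorem \ref{thm_main} from a result on the local parabolic equation, which takes the place of the boundary control method.

\begin{thm}\label{thm_heat}
Let $P_j(t)$, $j=1,2$, be as in \eqref{eq_P}, and let $H_j(t,y;s,x)$ be the heat kernel of $\p_t+P_j(t)$. Let $\cO$ be a common nonempty open set over which $P_1=P_2$. Assume that
\begin{equation}\label{eq_kernels}
H_1(t,y;s,x)=H_2(t,y;s,x),\qquad x,y\in\cO,\quad 0<s<t<T.
\end{equation}
Then there is a gauge transformation, equal to the identity over $\cO$, which intertwines the operators $\p_t+P_j$ and their heat kernels. If $P_1,P_2$ are independent of $t$, so is this transformation.
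\end{thm}

Let us describe the proof. Near a boundary point of the set where the operators are known to agree, we construct a mixed heat kernel $K(t,y;t-\tau,x)$. It carries solutions of the first equation to solutions of the second. At first it only obeys a bound of the form $\exp((r^2-|x-y|^2/8)/\tau)$ with some $r>0$. We let $r$ depend on $(t,y)$ and decrease it until it vanishes near the boundary point. For $\tau\ll r^2$ the bound improves because the pair of equations satisfied by $K$ is subelliptic with respect to this weight. For $\tau\gtrsim r^2$ it improves by testing against exponential solutions. Both arguments need $g_1-g_2$ to be small compared with $r$, and the bound itself gives $g_1-g_2=O(r^{3/2})$.

The general plan is that of OpenAI's solution of the smooth anisotropic Calder\'on problem \cite{OpenAI}. It consists of a mixed kernel, a shrinking radius, a superlinear bound for $g_1-g_2$ obtained by interpolation, and a global matching of points by values of solutions, which goes back to \cite{LLS}. That work uses Green functions and spherical harmonics. The parabolic kernel and the estimates that shrink the radius are the new ingredients here.

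\begin{rem}
Two natural strengthenings of Theorem \ref{thm_heat} are false. First, $x$ and $y$ in \eqref{eq_kernels} cannot be confined to two separated sets, by Ylinen's examples \cite{Ylinen}. Second, the principal symbol cannot be complex. Let $F(x)=x+i\theta(x)$, where $0\ne\theta\in C_0^\infty(\R^n\setminus\overline\cO;\R^n)$ is small in $C^1$, and let $-P$ be the Laplacian of the complex metric $(F')^{\mathsf T}F'$. Then $e^{-tP}f=(e^{t\Delta}f)\circ F$ for $f\in C_0^\infty(\cO)$, so $P$ and $-\Delta$ satisfy \eqref{eq_kernels}.
\end{rem}

\subsection{Previous literature}
The fractional Calder\'on problem originates in \cite{GSU}. Unknown metrics were recovered from source--to--solution data in \cite{FGKU,CO} and from exterior data in \cite{FGKRSU}; see \cite{Chien} for unitary connections. On closed manifolds, the metric and an additive potential are recovered together in \cite{FKU}, where a Euclidean version is announced. Fractional powers of parabolic operators are studied in \cite{LLR,BS,LLU,Lin}, always with a principal part that is independent of time.

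The boundary control method \cite{BK} was extended to non-self-adjoint operators under geometric control or convexity conditions in \cite{KL,KOP}. For the local elliptic problem, the theorem of \cite{OpenAI} has been extended to complex magnetic and electric potentials in \cite{Local}, which is the closest local counterpart of case (S). For the local heat equation, time-dependent lower order terms have been recovered when the metric is known and is Euclidean \cite{Isakov,CK} or conformally transversally anisotropic \cite{LP}. We know of no earlier result that determines a general time-dependent metric, for either the fractional or the local heat equation.

\subsection{Organization of the paper}
Section \ref{sec_prelim} treats the direct problem. Section \ref{sec_reduction} reduces Theorem \ref{thm_main} to Theorem \ref{thm_heat}. Section \ref{sec_local} contains the local continuation argument, and Section \ref{sec_global} completes the proof of Theorem \ref{thm_heat}. Appendix \ref{app} contains two semiclassical lemmas.

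\section{The fractional operator and the exterior Dirichlet problem}\label{sec_prelim}

\subsection{Some facts about the heat equation}
By Lions' theorem, $\p_t+P(t)$ has a bounded, strongly continuous propagator $U(t,s)$ on $L^2(M;V)$. Its kernel $H(t,y;s,x)$, a density in $x$, is smooth for $s<t$ and solves the transposed equation in $(s,x)$. If $(\p_t+P)u=F$ and $\phi$ is real, bounded and Lipschitz, integration by parts gives
\begin{equation}\label{eq_energy}
\frac12\frac d{dt}\|e^\phi u\|^2\le\int\big(\p_t\phi+|d\phi|^2_{g(t)}+C|d\phi|+C\big)|e^\phi u|^2+\|e^\phi F\|\,\|e^\phi u\|.
\end{equation}
We use two standard consequences of \eqref{eq_energy} and of interior estimates, obtained by taking for $\phi$ a multiple of a truncated distance function. If $u$ solves the homogeneous equation in $(s,s+\tau)\times\cN$ with zero initial value, and $Z\Subset\cN$, then
\begin{equation}\label{eq_flat}
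\|u(s+\tau)\|_{L^2(Z)}\le Ce^{-c/\tau}\sup_t\|u(t)\|_{L^2(\cN)}.
\end{equation}
In coordinates, near a point of space-time at which $g$ is the identity matrix,
\begin{equation}\label{eq_gauss}
|H|+\tau^{1/2}|\nabla_xH|\le C\tau^{-n/2}e^{-|x-y|^2/(5\tau)},\qquad\tau=t-s.
\end{equation}

We also use unique continuation \cite{SS}: a solution in an open set that vanishes near $(t,x)$ vanishes near the whole component of $(t,x)$ in the time slice of that set. The proof is by Carleman estimates, so it applies to systems with scalar principal part and to the transposed equation.

\subsection{Solvability of the exterior Dirichlet problem}
In case (T) the semigroup is
\[
(e^{-\tau\cH}u)(t)=U(t,t-\tau)u(t-\tau)\quad\text{for }t>\tau,
\]
and it is zero for $t\le\tau$. We equip $L^2(\wh M)$ with the weight $e^{-2\lambda t}$, $\lambda$ large, so that $\|e^{-\tau\cH}\|\le e^{-(\lambda-C)\tau}$. Thus $\cH$ is maximal accretive in both cases. On its domain,
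\begin{equation}\label{eq_bal}
\cH^\alpha u=\frac1{\Gamma(-\alpha)}\int_0^\infty(e^{-\tau\cH}u-u)\frac{d\tau}{\tau^{1+\alpha}}.
\end{equation}
For $u\in L^2$ this formula defines $\cH^\alpha u$ as a distribution.

Kato's theorem \cite[Theorem 1.1]{Kato} states that $\cH^{\alpha/2}$ and $\cH^{*\alpha/2}$ have the same domain, and that $\|\cH^{\alpha/2}v\|^2$, $\|\cH^{*\alpha/2}v\|^2$ and $\re(\cH^{\alpha/2}v,\cH^{*\alpha/2}v)$ are comparable. Let $\mathcal X$ be the closure of $C_0^\infty(\wh\Omega)$ in this domain. Then $\cH^\alpha+q:\mathcal X\to\mathcal X^*$ is an isomorphism. In case (T) this follows from the Lax--Milgram lemma, since \eqref{eq_bal} gives $\re(\cH^\alpha v,v)\ge(\lambda-C)^\alpha\|v\|^2$. In case (S) the embedding $\mathcal X\subset L^2$ is compact, so the operator is Fredholm of index zero, and it is injective by assumption. The energy solution of \eqref{eq_ext} is $u^f=f+v^f$, where $v^f\in\mathcal X$ and
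\begin{equation}\label{eq_v}
(\cH^\alpha+q)v^f=-\cH^\alpha f\ \text{ in }\wh\Omega,\qquad \|v^f\|_{L^2}\le C\|\cH^\alpha f\|_{L^2(\wh\Omega)}.
\end{equation}

By \eqref{eq_flat}, $\|e^{-\tau\cH}f\|_{L^2(\wh\Omega)}\le Ce^{-c/\tau}$, and likewise for $\cH^kf$. Integration by parts in \eqref{eq_bal} therefore gives
\begin{equation}\label{eq_powers}
\cH^\alpha\cH^kf=\frac1{\Gamma(-\alpha-k)}\int_0^\infty e^{-\tau\cH}f\,\frac{d\tau}{\tau^{1+\alpha+k}}\quad\text{in }\wh\Omega,\qquad k=0,1,\dots
\end{equation}

\section{Proof of Theorem \ref{thm_main}. Reduction to the heat kernel}\label{sec_reduction}

\subsection{A unique continuation result}
We use the moment argument of \cite{FGKU}. Suppose that $\psi$ is continuous, $|\psi(\tau)|\le Ce^{-c/\tau}$, and $\int_0^\infty\psi(\tau)\tau^{-1-\alpha-k}d\tau=0$ for $k=0,1,\dots$. Then $\psi=0$, because the Fourier transform of $1_{s>0}\,s^{\alpha-1}\psi(1/s)$ is holomorphic near $\R$ and vanishes to infinite order at $0$. The next lemma adapts \cite[Lemma 3.1]{FGKRSU}.

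\begin{lem}\label{lem_flows}
For $f\in C_0^\infty(\wh W_1)$ and $\tau>0$ we have $e^{-\tau\cH_1}u_1^f=e^{-\tau\cH_2}u_2^f$ on $\wh\cO$.
\end{lem}

\begin{proof}
Let $D(\tau)$ be the difference. In case (S) it solves the heat equation in $\cO$ with zero initial value. In case (T) the same holds for $t\mapsto D(t-s)(t,\cdot)$, for almost every $s$. Let $\phi$ be a test section in $\wh W_2$ and put $\psi(\tau)=\langle D(\tau),\phi\rangle$. Then $\psi^{(k)}=\langle D,(-\cH^{\mathsf T})^k\phi\rangle$, which is $O_k(e^{-c/\tau})$ by \eqref{eq_flat}. Testing the equality of the data against $(\cH^{\mathsf T})^k\phi$ gives $\int_0^\infty\psi^{(k)}\tau^{-1-\alpha}d\tau=0$. After integration by parts, the moment argument shows that $\psi=0$. Hence $D=0$ on $\wh W_2$, and then on $\wh\cO$ by unique continuation.
\end{proof}

\subsection{From the exterior Dirichlet--to--Neumann map to the heat kernel}

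\begin{lem}
Under the assumptions of Theorem \ref{thm_main}, the equality \eqref{eq_kernels} holds.
\end{lem}

\begin{proof}
By unique continuation in $(s,x)$, it suffices to show that $e^{-\tau\cH_1}f=e^{-\tau\cH_2}f$ on $\wh Z$, for $f\in C_0^\infty(\wh W_1)$ and $Z\Subset\cO$.

\emph{Case {\rm(T)}.} Put $f_\xi=e^{i\xi t}f$, so that $e^{-\tau\cH_j}f_\xi=e^{i\xi(t-\tau)}e^{-\tau\cH_j}f$. By \eqref{eq_v}, \eqref{eq_powers} and the Riemann--Lebesgue lemma, $v_j^{f_\xi}\to0$ in $L^2$ as $\xi\to\infty$. Lemma \ref{lem_flows} gives
\[
\|e^{-\tau\cH_1}f-e^{-\tau\cH_2}f\|_{L^2(\wh Z)}\le C\big(\|v_1^{f_\xi}\|+\|v_2^{f_\xi}\|\big)\to0.
\]

\emph{Case {\rm(S)}.} Let $S_j(t)\phi$ solve $(\p_t^2+P_j)w=0$ with Cauchy data $(0,\phi)$. The energy estimate gives $\|S_j(t)\|+\|S_j'(t)\|\le Ce^{C|t|}$ on $L^2$. The Laplace transform of $S_j$ is $(P_j+\lambda^2)^{-1}$. Hence two heat flows agree on $Z$ if and only if the corresponding waves do. Put $D(t)=(S_1(t)f-S_2(t)f)|_Z$ and $f_k=(-P)^kf$. Lemma \ref{lem_flows} gives, on $Z$,
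\[
D^{(2k)}(t)=S_1(t)f_k-S_2(t)f_k=S_2(t)v_2^{f_k}-S_1(t)v_1^{f_k}.
\]
By \eqref{eq_v} and \eqref{eq_powers}, $\|v_j^{f_k}\|\le C^{k+1}(2k)!$. Thus $D$ is real analytic on $\R$. The first equality shows that all its derivatives vanish at $t=0$, so $D=0$.
\end{proof}

\subsection{From the heat kernel to the operator, the domain and the potential}
We apply Theorem \ref{thm_heat} and use the resulting transformation to identify the manifolds, the operators and the heat kernels. By Lemma \ref{lem_flows} and unique continuation, the heat flow of $v_1^f-v_2^f$ vanishes. Hence $v_1^f=v_2^f$.

The sections $v_j^f$ are dense in $\mathcal X_j$, and so in $L^2(\wh\Omega_j)$. Indeed, let $\phi\in\mathcal X_j$ satisfy $(\cH_j^\alpha f,\phi)=0$ for all $f\in C_0^\infty(\wh W_1)$. By \eqref{eq_powers} and the moment argument, $e^{-\tau\cH_j^*}\phi=0$ on $\wh W_1$ for all $\tau$. Unique continuation gives $\phi=0$, and the density follows from \eqref{eq_v}.

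It follows that the open sets $\wh\Omega_1$ and $\wh\Omega_2$ differ by a null set, so they have the same closure. On their intersection, \eqref{eq_ext} gives $(q_1-q_2)v_1^f=0$ for all $f$, so $q_1=q_2$ almost everywhere. This proves Theorem \ref{thm_main}, given Theorem \ref{thm_heat}.

\section{Local continuation of the operator}\label{sec_local}

From now on $\cH_j=\p_t+P_j(t)$ and $\wh W=(0,T)\times W$. Suppose that two open subsets of $\wh M_1$ and $\wh M_2$ are identified with a neighborhood of $0\in\R^{1+n}$. The first coordinate is the time, shifted by a common constant, and the space coordinates may depend on time. The bundles, of rank $m$, are trivialized there. We write
\[
\cH_j=\p_t-g_j^{kl}\p_k\p_l+B_j^k\p_k+C_j,\qquad h=(g_2^{kl}-g_1^{kl}).
\]

\begin{prop}\label{prop_local}
Let $\cU$ be one open side of a smooth hypersurface through $0$ whose conormal at $0$ is not a multiple of $dt$. Assume the following.
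\begin{itemize}
\item[(i)] $\cH_1=\cH_2$ on $\cU$, and $H_1=H_2$ on $\cU\times\cU$.
\item[(ii)] $\mathcal F$ is a linear space of pairs $(u_1,u_2)$ with $\cH_ju_j=0$ in a fixed neighborhood of $0$ and $u_1=u_2$ on $\cU$. The spatial $3$-jets at $0$ of the sections $u_1$ take all possible values.
\end{itemize}
Then the identification can be changed near $0$, preserving time and without changing it on $\cU$, so that $u_1=u_2$ in one neighborhood of $0$ for all pairs in $\mathcal F$.
\end{prop}

\subsection{Normalization}
After a change $x\mapsto Gx+tb$, we may assume that $g_j(0)=I$ and that the outer normal of $\cU$ at $0$ is $(0,e_n)$. Choose $m$ pairs in $\mathcal F$ with independent values at $0$, and use them as frames on the two sides. Choose $nm$ further pairs with independent spatial gradients at $0$. We call these $(n+1)m$ pairs \emph{basic}. Near the origin there are unique smooth matrices $J^k(t,x,y)$ such that
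\[
u_2(t,y)=u_1(t,x)+J^k(t,x,y)\p_ku_1(t,x)\quad\text{for all basic pairs.}
\]
We have $J^k=(y_k-x_k)I+O(|(t,x,y)|^2)$, and $J^k(t,x,x)=0$ on $\cU$. By the implicit function theorem, the equations $\re\tr J^k=0$, $1\le k\le n$, define a local diffeomorphism $y=y(t,x)$ which is the identity on $\cU$. We use it to change the coordinates on $\wh M_2$. We then have an operator $J=I+J^k(t,x)\p_k$ with
\begin{equation}\label{eq_J}
u_2=Ju_1\ \text{ for all basic pairs},\qquad\re\tr J^k=0.
\end{equation}

Write $Y=(t,y)$, and put
\[
\omega(Y)=|Y+(0,Re_n)|-R,\qquad D_d=\{\omega\le d\},\qquad\Sigma_d=D_d\setminus\cU .
\]
We fix $R>0$ so small that $D_0\setminus\{0\}\subset\cU$ and that the following holds in the ball $|Y|\le20R$. The metrics are within one percent of the Euclidean one, \eqref{eq_gauss} and \eqref{eq_J} are valid, finitely many pairs span the spatial $3$-jets at every point, and Euclidean balls in the time slices are strongly convex for both metrics. Note that $\omega\ge0$ on $\Sigma_d$, and that $\Sigma_d$ shrinks to $\{0\}$ as $d\to0$.

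\subsection{The mixed heat kernel}

\begin{lem}\label{lem_holder}
Let $\mathcal L$ be $\cH_2$ or $\cH_1^*$, let $\cN$ be a neighborhood of $0\in\R^n$, and let $\epsilon>0$. There are a neighborhood $\cN'$ of $0$, an open set $Z\Subset\cN$ and constants $C,\tau_1>0$ such that $[-\tau_1,\tau_1]\times\overline Z\subset\cU$ and the following holds. If $|t|+\tau\le\tau_1$, $I=(t-\tau/10,t+\tau/10)$ and $\mathcal Lu=0$ in $I\times\cN$, then
\begin{equation}\label{eq_holder}
\sup_{\cN'}|u(t,\cdot)|\le C\big(e^{\epsilon\mu/\tau}\|u\|_{L^2(I\times Z)}+e^{-\mu/\tau}\|u\|_{L^2(I\times\cN)}\big),\qquad\mu\ge1.
\end{equation}
\end{lem}

\begin{proof}
Let $\beta(x)=2-e^{-\lambda\omega(0,x)}$ and $\theta(t')=\varkappa\tau/((\tau/20)^2-(t'-t)^2)$. We use the Carleman estimate of Fursikov and Imanuvilov \cite[Chapter I]{FI}, see also \cite[Section 7]{LRL}. For a large fixed $\lambda$, all $\varkappa\ge\varkappa_0$, and all smooth $v$ with spatial support in a fixed small neighborhood of $0$, it gives
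\[
\|e^{-\theta\beta}v\|\le C\|e^{-\theta\beta}\mathcal Lv\|\quad\text{in }L^2(\{|t'-t|<\tau/20\}).
\]
The constants do not depend on $t$ and $\tau$, since the proof uses $\theta$ only through the bounds $\theta\ge\varkappa$, $|\theta'|\le\theta^2/\varkappa$ and $|\theta''|\le\theta^3/\varkappa^2$.

Let $\chi_0\in C_0^\infty(\cN)$ have small support and equal $1$ near $0$. For some $c>0$, the set $\supp d\chi_0\cap\{\beta\le1+c\}$ lies in the slice $t=0$ of $\cU$. For small $\gamma>0$, let $\chi_1=1$ on $\{\beta\ge1-\gamma/2\}$ and $\chi_1=0$ on $\{\beta\le1-\gamma\}$. Then $\supp d(\chi_0\chi_1)\cap\{\beta\le1+c\}$ is a compact subset of that slice. Let $Z$ be a small neighborhood of it.

Apply the Carleman estimate to $\chi_0\chi_1u$. We have $\theta\ge\theta_0:=400\varkappa/\tau$, and $\theta\beta\le(1+\gamma)\theta_0$ when $|x|$ and $|t'-t|/\tau$ are small. With interior estimates, we obtain
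\[
\sup_{\cN'}|u(t,\cdot)|\le C_\gamma\tau^{-C}\big(e^{2\gamma\theta_0}\|u\|_{L^2(I\times Z)}+e^{-(c-\gamma)\theta_0}\|u\|_{L^2(I\times\cN)}\big).
\]
Take $\varkappa=C_1\mu$ with $C_1$ large, and then $\gamma$ small.
\end{proof}

\begin{lem}\label{lem_K}
There are $\tau_0\in(0,R/12)$, a ball $\cN\subset\{|x|<R/4\}$ centered at $0$, a function $\chi\in C_0^\infty(\cN)$ equal to $1$ near $0$, and a smooth matrix $K(t,y;s,x)$, defined for $x,y\in\cN$ and $-3\tau_0<s<t<3\tau_0$, with the following properties. Here $\tau=t-s$.
\begin{itemize}
\item[(a)] $K$ is annihilated by $\cH_2$ in $(t,y)$ and by $\cH_1^{\mathsf T}$ in $(s,x)$.
\item[(b)] $K=H_1$ if $(t,y)\in\cU$, and $K=H_2$ if $(s,x)\in\cU$.
\item[(c)] For every $\epsilon>0$ and all $(t,y)$ in a neighborhood of $0$ depending on $\epsilon$,
\[
|K|+|\nabla_xK|\le C_\epsilon e^{(\epsilon-|x-y|^2/6)/\tau}.
\]
\item[(d)] Let $(t,y)$ be near $0$ and $\tau\le\tau_0$. If $\cH_ju_j=0$ on $[t-\tau,t+\tau]\times\cN$ and $u_1=u_2$ on $\cU$, then
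\[
\Big|u_2(t,y)-\int K(t,y;s,x)\chi(x)u_1(s,x)\,dx\Big|\le Ce^{-c/\tau}\sup_{[t-\tau,t+\tau]\times\cN}(|u_1|+|u_2|).
\]
\end{itemize}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem_holder} with $\epsilon=1/4$ to both operators, taking for $\cN'$ a common ball. All times below are so small that the lemma applies and that the slices of $\cU$ meet $\cN'$. Let $\phi\in L^2(\cN')$ have norm $1$.

We first use the duality argument for quantitative Runge approximation, cf.\ \cite{RS}. For $b\in L^2(M_1)$, apply \eqref{eq_holder} at time $s$, with $\mu=k=1,2,\dots$, to $v(s')=U_1(s+\tau/2,s')^*b$. This gives
\[
|(U_1(s+\tau/2,s)\phi,b)|\le C\big(e^{k/(4\tau)}\|v\|_{L^2(I\times Z)}+e^{-k/\tau}\|b\|\big).
\]
By the Hahn--Banach theorem there is $f_k\in L^2(I\times Z)$ with $\|f_k\|\le Ce^{k/(4\tau)}$ and
\[
\|u_{1,k}(t)-U_1(t,s)\phi\|_{L^2}\le Ce^{-k/\tau},\qquad t\ge s+\tau/2.
\]
Here $u_{j,k}$ solves $\cH_ju_{j,k}=f_k$ with zero initial value. By (i), $u_{1,k}=u_{2,k}$ on $\cU$. For $t\ge s+\tau/2$, the $L^2$ norm of $u_{2,k+1}-u_{2,k}$ is therefore $O(e^{-k/\tau})$ on $\cU$ and $O(e^{k/(2\tau)})$ on $M_2$. By \eqref{eq_holder} with $\mu=k$, this difference is $O(e^{-k/(2\tau)})$ on $[s+\tau,s+2\tau]\times\cN'$. Thus $u_{2,k}$ converges there to a solution of size $O(e^{C/\tau})$ which equals $U_1(t,s)\phi$ on $\cU$.

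A solution with this last property is unique, by unique continuation. Hence the solutions for different $\tau$ fit together, and they depend linearly on $\phi$ and, by compactness, continuously on $s$. Let $K$ be the kernel of this linear map. Uniqueness gives (b). It also shows that $\iint K\,\cH_1\phi\,dx\,ds=0$ when $\phi(s,x)$ is a test section supported in $s<t$, because this integral is a solution that vanishes on $\cU$. This proves (a). By interior estimates in both sets of variables, $K$ is smooth and $|K|+|\nabla_xK|\le Ce^{C/\tau}$ on a smaller ball $\cN$.

For (c), fix $(s,x)$ and apply Lemma \ref{lem_holder} to $K$ and $\nabla_xK$ on the ball $|y|<\epsilon$. On $I\times Z$ they are $O(e^{(C\epsilon-|x|^2/6)/\tau})$, by (b) and \eqref{eq_gauss}. Choose $\mu$ so large that the second term in \eqref{eq_holder} obeys the same bound, and use $\epsilon/\mu$ as the small parameter of the lemma. This gives (c) with $C\epsilon$ in place of $\epsilon$ for small $\tau$. For the other $\tau$ the bound is trivial.

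The difference in (d) is a solution in $(t,y)$ of size $O(e^{C/\tau})\sup(|u_1|+|u_2|)$. On $\cU$ it equals $u_1(t)-U_1(t,s)(\chi u_1(s))$. By \eqref{eq_flat}, the $L^2$ norm of the latter near $y=0$ is $O(e^{-c/\tau})\sup|u_1|$. We conclude by \eqref{eq_holder}, with $\mu$ large and then $\epsilon$ small, after decreasing $\tau_0$.
\end{proof}

For $Y=(t,y)$ near $0$ and $0<\tau\le\tau_0$, write $K_\tau(Y,x)=K(t,y;t-\tau,x)$ and
\[
E(\tau,Y)^2=\tau^{n/2}\int|\chi(x)K_\tau(Y,x)|^2e^{|x-y|^2/(4\tau)}dx .
\]
By (b) and \eqref{eq_gauss}, $E\le C$ for $Y\in\cU$. For any $Y$, the points with $(t-\tau,x)\in\cU$ contribute at most $C$ to $E^2$. By (c),
\begin{equation}\label{eq_E0}
E(\tau,Y)\le C_\epsilon e^{\epsilon/\tau}\quad\text{in a neighborhood of $0$ depending on $\epsilon$.}
\end{equation}
Apply the inequality \eqref{eq_energy} for the transposed equation to $\chi K_{\tau'}$, with $\phi=|x-y|^2/(6\tau'+\tau)$. The bracket in \eqref{eq_energy} is bounded above. The source lies on $\supp d\chi$, where its weighted norm is bounded, by (c) with a small fixed $\epsilon$. Hence, for $Y$ near $0$,
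\begin{equation}\label{eq_E1}
\tau^{n/2}\int|\chi K_{\tau'}|^2e^{2|x-y|^2/(7\tau)}dx\le C\big(E(\tau/2,Y)^2+1\big),\qquad\tau/2\le\tau'\le\tau.
\end{equation}

\subsection{An estimate by exponential solutions}

\begin{lem}\label{lem_low}
For every $\vartheta>0$ there is $C_\vartheta$ such that
\[
E(\tau,Y)\le\vartheta E(\tau/2,Y)+C_\vartheta
\]
whenever $Y\notin\cU$ lies in a fixed small neighborhood of $0$, $0<\tau\le\tau_0$, and $|h|\le\tau^{1/2}$ on $D_{\omega(Y)}$.
\end{lem}

\begin{proof}
We first construct solutions of the kind used in \cite{CK}. Let $|z+Re_n|<R/2$. For $|t|\le R/2$, let $\psi_j(t,x)$ be the $g_j(t)$-distance from $z$ to $x$. These two functions agree for $x$ near $z$. For $x\ne z$,
\[
e^{-\lambda^2t+\lambda\psi_j}\cH_j(e^{\lambda^2t-\lambda\psi_j}b)=\lambda(2g_j^{kl}\p_k\psi_j\p_l+\mathsf M_j)b+\cH_jb,
\]
where $\mathsf M_j$ is a smooth matrix. Solve the transport equations along the geodesics from $z$, with the same data for $j=1,2$ on a small geodesic sphere about $z$. We get matrices $b_j=\sum_{i\le N}\lambda^{-i}b_{j,i}$ for which the right side is $O(\lambda^{-N})$. We choose the data so that $b_j=0$ near $t=-R/2$ and $b_{j,0}$ is invertible for $|t|\le R/4$.

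Multiply $e^{\lambda^2t-\lambda\psi_j}b_j$ by a cutoff function of $\psi_j$, supported in $0<\psi_j<9R$ and equal to $1$ between the small sphere and $\psi_j=6R$. The cutoff near $z$ produces a source $f$ which is supported in $\cU$ and is the same for both $j$. Let $u_j$ solve $\cH_ju_j=f$ with zero initial value. Then $u_1=u_2$ on $\cU$. Apply \eqref{eq_energy} to the difference of the exact and the approximate solution, with
\[
\phi=-\lambda^2t+(\lambda-\lambda_0)\min(\psi_j,3R).
\]
For $\lambda_0$ large and $\lambda\ge\lambda_0$ the bracket is negative, and the weighted source is $O(\lambda^{-N})$. For $N$ large, interior estimates give
\begin{equation}\label{eq_GO}
u_j=e^{\lambda^2t-\lambda\psi_j}\big(b_{j,0}+O(\lambda^{-1})\big),\qquad|t|\le R/4,\quad x\in\cN .
\end{equation}

Suppose that the lemma fails. Then along some sequence we have $Y\to Y_\infty$, $E:=E(\tau,Y)\to\infty$ and $E(\tau/2,Y)\le E/\vartheta$. Necessarily $\tau\to0$. Put $G(w)=\tau^{n/2}E^{-1}(\chi K_\tau)(Y,y+\tau^{1/2}w)$. By \eqref{eq_E1},
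\[
\int|G|^2e^{|w|^2/4}dw=1,\qquad\int|G|^2e^{2|w|^2/7}dw\le C,
\]
and $G$ is locally bounded in $C^1$ by interior estimates. A subsequence therefore converges in $L^2(e^{|w|^2/4}dw)$ to some $G_\infty\neq0$.

The minimizing geodesics of both metrics from $z$ to $y$ lie in a slice of $D_{\omega(Y)}$. Hence $|\psi_1(Y)-\psi_2(Y)|\le C\tau^{1/2}$. Apply Lemma \ref{lem_K}(d) to \eqref{eq_GO} with $\lambda=\beta\tau^{-1/2}$, $\beta>0$, and multiply by $E^{-1}e^{-\lambda^2t+\lambda\psi_1(Y)}$. The term containing $u_2$ and the error tend to zero. In the limit,
\[
\int G_\infty(w)e^{-\beta w\cdot\nabla\psi_1(Y_\infty)}dw\;b_{1,0}(Y_\infty)=0.
\]
As $z$ and $\beta$ vary, $\beta\nabla\psi_1(Y_\infty)$ fills an open subset of $\R^n$. The Laplace transform of $G_\infty$ is entire, so $G_\infty=0$. This is a contradiction.
\end{proof}

\subsection{A semiclassical estimate}
Let $p\in(2,3)$ be given by Lemma \ref{lem_levi}. For $L>0$ and $0<\sigma\le d_0$, we define \emph{profiles} of two types:
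\[
\text{(I)}\quad\rho(d)=L(d+\sigma)^p,\qquad\qquad\text{(II)}\quad\rho(d)=L\big[\sigma\log(1+e^{(d-d_0/2)/\sigma})\big]^p.
\]
Put $\ell=\rho/\rho'$. In both cases $\rho^{1/p}$ is convex and $\log\rho$ is concave. Direct computation gives
\begin{equation}\label{eq_profile}
0\le\ell'\le\tfrac12,\qquad|\rho^{(i)}|\le C_i\rho\ell^{-i},\qquad \tfrac16d_0\le\ell(d_0)\le d_0,\qquad\tfrac18\le\frac{\rho(d_0)}{Ld_0^p}\le8,
\end{equation}
with constants independent of the parameters. Also $\ell(0)\ge d_0/3$ if $\sigma=d_0$. We write $\rho(Y)$ and $\ell(Y)$ for the values at $\omega(Y)$. For $Y\notin\cU$ near $0$, let $B_Y$ be the ball $B(Y,\ell(Y))\subset\R^{1+n}$. On it we have $e^{-2}\le\rho/\rho(Y)\le e$. Put
\[
\cM_\rho(Y)^2=\sup_{0<\tau\le\tau_0}\ell(Y)^{-n-1}\int_{B_Y}E(\tau,Y')^2e^{-2\rho(Y')/\tau}dY'.
\]

\begin{lem}\label{lem_high}
There is a positive integer $N$ such that the following holds with $\delta=1/N$. Let $\rho$ be a profile, $Y_0\notin\cU$, $r=\rho(Y_0)^{1/2}$ and $\ell=\ell(Y_0)$. Assume that $|Y_0|,r,\ell\le\delta$ and $\|h\|_{C^N(B_{Y_0})}\le r$. For type {\rm(II)} assume also that $r\le\delta\ell$. Then, for $\tau\le\delta r^2$,
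\begin{equation}\label{eq_high}
\ell^{-n-1}\int_{B(Y_0,\delta\ell)}E(\tau,Y)^2e^{-2(1-\delta)\rho(Y)/\tau}dY\le e^{-\delta r^2/\tau}\cM_\rho(Y_0)^2+N.
\end{equation}
\end{lem}

\begin{proof}
Suppose that \eqref{eq_high} fails for every large $N$. We suppress the index $N$ and pass to subsequences freely. Then $\hbar:=\tau/r^2\to0$, and $0<\cM:=\cM_\rho(Y_0)<\infty$. We may assume that all profiles have the same type and that $r/(r+\ell)\to a\in[0,1]$. For type (II) we have $a=0$.

\emph{Localization.} The points with $(t-\tau,x)\in\cU$ contribute at most $C$ to the left side of \eqref{eq_high}. By \eqref{eq_E1}, those with $|x-y|\ge20r$ contribute at most $Ce^{-14/\hbar}(e^{4e/\hbar}\cM^2+1)$. Let $\mathcal B$ be the set of the remaining $(Y,x)$ with $|Y-Y_0|<\delta\ell$. It contributes at least $\frac12e^{-\delta/\hbar}\cM^2$. Writing $\mathcal W_\tau=|K_\tau|^2e^{(|x-y|^2/4-2\rho(Y))/\tau}$, we get
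\[
\int_{\mathcal B}\mathcal W_\tau\ge e^{-o(1)/\hbar}\int_{1/2}^2\int_{B_{Y_0}}\int_{|x-y|<30r}\mathcal W_{w_0\tau}\,dx\,dY\,dw_0 .
\]
Put $\nu=\hbar r\ell^2/(r+\ell)$, so that $\nu=o(\ell)$. Divide the $t$ axis into intervals of length $\hbar\nu$. The concentric intervals of length $\nu$ overlap $O(1/\hbar)$ times. So for one of them, with center $t_1$, the last inequality remains true with a nonzero left side when $t$ is restricted to the short interval on the left and to the long one on the right.

Let $y_0$ be the spatial part of $Y_0$. Introduce $X=(w_0,w,z_0,z)$ by
\[
t=t_1+\nu z_0,\qquad y=y_0+\ell z,\qquad x=y+rw,
\]
and put
\[
F(X)=c_NK_{w_0\tau}(t,y,x),\qquad\varphi_N(X)=\frac{r^{-2}\rho(t,y)-|w|^2/8}{w_0}.
\]
Choose $c_N$ so that $e^{-\varphi_N/\hbar}F$ has $L^2$ norm $1$ on
\[
\mathcal V=\{1/2<w_0<2,\ |w|<30,\ |z_0|<1/2,\ |z|<1/2\}.
\]
Cover $|w|\le20$ by $O(\hbar^{-n})$ balls of radius $\hbar$. For one of them, the part of $\mathcal B$ over this ball and over the short interval carries mass at least $e^{-o(1)/\hbar}$ at $w_0=1$. We may assume that these balls converge to a point $w_*$. Interior estimates in $(w_0,w)$ show that $e^{-\varphi_N/\hbar}F$ has norm at least $e^{-o(1)/\hbar}$ on sets shrinking to $X_0=(1,w_*,0,0)$.

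On $\mathcal B$ we have $\omega(t-\tau,x)\ge0$. Since $\nabla\omega(Y_0)\to(0,e_n)$, this gives $\omega(Y_0)+rw_{*n}\ge-o(r+\ell)$. For type (I) we have $\omega(Y_0)\le3\ell$, and therefore
\begin{equation}\label{eq_side}
aw_{*n}+3(1-a)\ge0.
\end{equation}

\emph{The limiting equations.} By \eqref{eq_profile}, we may assume that $\varphi_N$ converges in $C^\infty$ to
\begin{equation}\label{eq_phi}
\varphi=\frac{\varrho(z_n)-|w|^2/8}{w_0},\qquad\varrho(0)=\varrho'(0)=1,\qquad\varrho''(0)=\kappa .
\end{equation}
Here $\kappa=\lim(1-\ell')\le1$, and $\kappa=1-1/p$ for type (I). By Lemma \ref{lem_K}(a), $K_\tau$ is annihilated by
\[
Q_1=\hbar^2r^2(\p_\tau+P_{1,x}^{\mathsf T}),\qquad Q_2=\frac{\hbar^2r\ell^2}{r+\ell}(P_{1,x}^{\mathsf T}-P_{2,y}-\p_t).
\]
We have $\p_x=r^{-1}\p_w$ and $\p_y=\ell^{-1}\p_z-r^{-1}\p_w$. The coefficient of $\hbar^2\p_{w_k}\p_{w_l}$ in $Q_2$ is
\[
\frac{\ell^2}{r(r+\ell)}\big(g_2^{kl}(t,y)-g_1^{kl}(t-w_0\tau,x)\big).
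\]
By the assumption on $h$, it is $O(\ell)$ together with all its $X$-derivatives. Hence $Q_1$ and $Q_2$ have the form \eqref{eq_Q}. The conclusions of Lemmas \ref{lem_defect} and \ref{lem_levi} now contradict each other.
\end{proof}

We fix $N$ and $\delta$, and combine the last two lemmas.

\begin{lem}\label{lem_step}
There are $\delta_0>0$ and $A_0\ge1$ with the following property. Let $\rho$ be a profile such that
\begin{gather}
d_0,\ \rho(d_0)\le\delta_0,\qquad\text{and, for type {\rm(II)},}\quad\rho^{1/2}\le\delta_0\ell\ \text{ on }[0,d_0],\label{eq_size}\\
\|h\|_{C^N(D_d)}\le\delta_0\rho(d)^{1/2},\qquad0\le d\le d_0.\label{eq_metric}
\end{gather}
Assume that $\cM_\rho\le A$ on $\Sigma_{d_0}$, where $A\ge A_0$. Let $\tilde\rho$ be a profile with $\tilde\rho\ge(1-\delta)\rho$ and $\ell/2\le\tilde\ell\le2\ell$ on $[0,d_0]$. Then $\cM_{\tilde\rho}(Y)\le A$ for all $Y\in\Sigma_{d_0}$ with $\omega(Y)+4\ell(Y)\le d_0$.
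\end{lem}

\begin{proof}
The part of $B(Y,\tilde\ell(Y))$ in $\cU$ contributes at most $C$ to $\cM_{\tilde\rho}(Y)^2$. Cover the rest by $C\delta^{-n-1}$ balls $B(Y_i,\delta\ell(Y_i))$ with centers in it. By \eqref{eq_profile}, $\ell(Y_i)$ is comparable to $\tilde\ell(Y)$ and $B_{Y_i}\subset D_{d_0}$. Let $\mu\ge1/\delta$. If $\rho(Y_i)\ge\mu\tau$, we use Lemma \ref{lem_high} on the $i$-th ball. Otherwise we use Lemma \ref{lem_low}, whose assumption follows from \eqref{eq_metric} when $\delta_0^2e\mu\le1$. This gives
\[
\cM_{\tilde\rho}(Y)^2\le C\delta^{-n-1}\big[(e^{-\delta\mu}+\vartheta^2e^{4e\mu})A^2+C_\vartheta^2+N\big].
\]
Choose $\mu$ large, then $\vartheta$ and $\delta_0$ small, and finally $A_0$ large.
\end{proof}

\subsection{From the bound on the kernel to a bound on the metrics}

\begin{lem}\label{lem_metric}
Let $\rho$ be a profile with $d_0$ and $\rho(d_0)$ small, and let $\cM_\rho\le A$ on $\Sigma_{d_0}$, where $A\ge1$. Let $0\le d\le d_0$, and assume that $b:=A\rho(d)^{1/2}\le1$. Then
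\[
\|h\|_{C^N(D_d)}\le Cb^{3/2},\qquad\|u_1-u_2\|_{L^2(D_d)}\le C_ub\quad\text{for }(u_1,u_2)\in\mathcal F.
\]
The constants do not depend on $\rho$, $A$ and $d$.
\end{lem}

\begin{proof}
Fix a pair in $\mathcal F$ and a point $Y$. Subtract a linear combination of basic pairs, with bounded coefficients, so that the spatial $1$-jet of the first component vanishes at $Y$. By \eqref{eq_J}, the second component then takes the value $(u_2-Ju_1)(Y)$ at $Y$. The first is $O(\tau+|x-y|^2)$ at $(t-\tau,x)$. Lemma \ref{lem_K}(d) and the Cauchy--Schwarz inequality give
\[
|u_2-Ju_1|(Y)\le C\tau(1+E(\tau,Y)).
\]
Subtracting constants only, we get in the same way $|u_2-u_1|(Y)\le C\tau^{1/2}(1+E(\tau,Y))$.

Both differences vanish on $\cU$. By Besicovitch's theorem, cover $\Sigma_d$ with bounded overlap by balls $B_{Y_i}$, $Y_i\in\Sigma_d$. Taking $\tau=\rho(Y_i)$ on $B_{Y_i}$, we obtain
\[
\|u_2-Ju_1\|_{L^2(D_d)}\le Cb^2,\qquad\|u_2-u_1\|_{L^2(D_d)}\le Cb.
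\]
These are fixed smooth functions, and $D_d$ is a ball of radius between $R$ and $2R$. By interpolation with high Sobolev norms, they are $O(b^{3/2})$ and $O(b^{3/4})$ in $C^{N+2}(D_d)$, respectively.

The operators $J-I$, $\cH_2-\cH_1$ and $\cH_2J-J\cH_1$ contain only spatial derivatives, of order at most $3$. Moreover,
\[
(\cH_2-\cH_1)u_1=\cH_2(u_1-u_2),\qquad(\cH_2J-J\cH_1)u_1=\cH_2(Ju_1-u_2).
\]
Apply this to finitely many pairs spanning the $3$-jets. In $C^N(D_d)$, the coefficients of the first two operators are then $O(b^{3/4})$, and those of the third are $O(b^{3/2})$. The second order part of the third operator is
\[
\big(-h^{kl}I-2g_2^{ki}\p_iJ^l+J^i\p_ig_1^{kl}+B_2^kJ^l-J^lB_1^k\big)\p_k\p_l .
\]
Take the real part of the trace. The second and third terms drop out by \eqref{eq_J}. The last two give $\re\tr((B_2^k-B_1^k)J^l)=O(b^{3/2})$. Hence $h=O(b^{3/2})$ in $C^N(D_d)$.
\end{proof}

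\subsection{Proof of Proposition \ref{prop_local}}

\emph{Step 1: Decreasing $\sigma$.} Fix the type, $L$ and $d_0$, and denote the profiles by $\rho_\sigma$. Suppose that \eqref{eq_size} holds for all $\sigma\in(0,d_0]$, and that
\begin{equation}\label{eq_start}
d_0^{-n-1}\int_{B(Y,d_0)}E(\tau,Y')^2dY'\le A_1^2\exp(2e^{-13}Ld_0^p/\tau),\qquad Y\in\Sigma_{d_0},\quad0<\tau\le\tau_0.
\end{equation}
Let $Y\in\Sigma_{d_0}$ satisfy $\omega(Y)+8\ell_\sigma(Y)>d_0$. By \eqref{eq_profile}, $d_0/30\le\ell_\sigma(Y)\le d_0$ and $\rho_\sigma\ge e^{-13}Ld_0^p$ on $B_Y$. Hence
\[
\cM_{\rho_\sigma}(Y)\le A:=\max(A_0,30^{n+1}A_1).
\]
For $\sigma=d_0$ this covers all of $\Sigma_{d_0}$.

Suppose now that, for each $\sigma$, the bound $\cM_{\rho_\sigma}\le A$ on $\Sigma_{d_0}$ implies \eqref{eq_metric}. Then this bound passes from $\sigma$ to any sufficiently close $\tilde\sigma$. Indeed, the points with $\omega+8\ell_{\tilde\sigma}>d_0$ have just been treated, and Lemma \ref{lem_step} applies to the others. The size of the step is uniform on compact subsets of $(0,d_0]$. We conclude that $\cM_{\rho_\sigma}\le A$ on $\Sigma_{d_0}$ for all $\sigma\in(0,d_0]$.

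\emph{Step 2: Profiles of type {\rm(I)}.} Take $L=\delta_0/(8d_0^p)$. For small $d_0$, \eqref{eq_size} holds, and \eqref{eq_start} follows from \eqref{eq_E0} with $\epsilon=e^{-13}\delta_0/8$. Since $h$ is smooth and vanishes on $D_0$, we have $\|h\|_{C^N(D_d)}\le Cd^2$. As $L\ge1$ and $p<3$, \eqref{eq_metric} holds for all $\sigma$ if $d_0$ is small. We fix such a $d_0$. By Step 1, $\cM_{\rho_\sigma}\le A$ for all $\sigma$.

Let $d_1\le d_0/3$ and take $\sigma=3d_1$. For $Y\in\Sigma_{d_1}$ we have $d_1\le\ell_\sigma(Y)\le2d_1$, and $\rho_\sigma\le125Ld_1^p$ on $B(Y,d_1)$. Thus \eqref{eq_start} holds with $(d_0,L,A_1)$ replaced by $(d_1,L',A_1')$, where $L'=125e^{13}L$ and $A_1'=2^{n+1}A$. These two constants do not depend on $d_1$.

\emph{Step 3: Profiles of type {\rm(II)}.} We use the parameters $d_1$ and $L'$. The constant $A'$ of Step 1 does not depend on $d_1$. On $[0,d_1]$ we have
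\[
\rho_\sigma\le8L'd_1^p,\qquad\rho_\sigma^{1/2}/\ell_\sigma\le C(L')^{1/2}d_1^{p/2-1}.
\]
Since $p>2$, \eqref{eq_size} holds for small $d_1$. If $\cM_{\rho_\sigma}\le A'$, then Lemma \ref{lem_metric} gives
\[
\|h\|_{C^N(D_d)}\le C(A')^{3/2}\rho_\sigma(d)^{3/4},
\]
which implies \eqref{eq_metric} for small $d_1$. By Step 1, $\cM_{\rho_\sigma}\le A'$ on $\Sigma_{d_1}$ for all $\sigma$. Finally, $\rho_\sigma(d_1/2)\to0$ as $\sigma\to0$. By Lemma \ref{lem_metric}, every pair in $\mathcal F$ satisfies $u_1=u_2$ on $D_{d_1/2}$, which is a neighborhood of $0$. \qed

\section{Proof of Theorem \ref{thm_heat}. Global continuation}\label{sec_global}

\emph{Step 1: Matched points.} Fix a ball $\cO_0\Subset\cO$. For $f\in C_0^\infty(\wh\cO_0)$, let $w_j^f$ solve $\cH_jw_j^f=f$ with zero initial value. Then $w_1^f=w_2^f$ on $\wh\cO$. For each $t\in(0,T)$, the sections $w_j^f(t)$ are dense in $C^\infty(M_j;V_j)$. Indeed, let a compactly supported distribution $\mu$ annihilate them. Then $\langle\mu,H_j(t,\cdot\,;s,x)\rangle$ vanishes for $s<t$ and $x\in\cO_0$, and hence for all $x$. Letting $s\to t$ gives $\mu=0$. In particular, finite spatial jets of $w_j^f(t)$ at finitely many points can be prescribed.

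Call a point of $\wh M_1$ \emph{matched} if near it there is a bundle isomorphism $\Psi$, covering a time-preserving local diffeomorphism $\Phi$ into $\wh M_2$, such that $w_1^f=\Psi^*w_2^f$ for all $f$. By the density just proved, $\Phi$ and $\Psi$ are unique, and $\Phi$ is injective on the set of matched points. Both are the identity over $\wh\cO$. At the other matched points, the difference of $\cH_1$ and the pullback of $\cH_2$ contains only spatial derivatives and annihilates all $w_1^f$. So it vanishes. In particular, each $\Phi_t$ is a local isometry.

Let $\mathcal G$ be the open set of points that can be joined to $\wh\cO$ by a path of matched points within their time slice. Unique continuation, first in $(t,y)$ and then in $(s,x)$, shows that $\Psi$ intertwines the heat kernels on $\mathcal G\times\mathcal G$.

\emph{Step 2: $\mathcal G=\wh M_1$.} Otherwise some path in a slice $t=t_0$, starting in $\cO$, has a first point $x_*$ outside $\mathcal G$. The image under $\Phi_{t_0}$ of the part before $x_*$ has finite length, so it lies in a compact set. Hence there is a point $x_1$ on this part whose distance to $x_*$ is less than half the injectivity radii at $x_1$ and at $\Phi_{t_0}(x_1)$. Let $\epsilon>0$ be small, so that $[t_0-\epsilon,t_0+\epsilon]\times\{x_1\}\subset\mathcal G$. Let $\cU$ be the largest of the sets
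\[
\big\{(t,x):\ \lambda^{-2}\operatorname{dist}_{g_1(t)}(x,x_1)^2+\epsilon^{-2}(t-t_0)^2<1\big\},\qquad\lambda>0,
\]
that is contained in $\mathcal G$. Its parameter satisfies $\lambda\le\operatorname{dist}_{g_1(t_0)}(x_*,x_1)$, and its boundary contains a point $Y_*\notin\mathcal G$. This point is not on the axis $x=x_1$, so the conormal there is not a multiple of $dt$.

On $\cU$ we have
\[
\Phi_t=\exp^{g_2(t)}_{\Phi_t(x_1)}\circ\,d\Phi_t(x_1)\circ\big(\exp_{x_1}^{g_1(t)}\big)^{-1}.
\]
This formula extends $\Phi$ to a time-preserving diffeomorphism near $\overline\cU$, and we use it to identify coordinates. Comparing first order terms, we find that $2g_1^{kl}\p_l\Psi=B_2^k\Psi-\Psi B_1^k$ on $\cU$. Along the geodesics from $x_1$ this is a linear ordinary differential equation. Its solution extends $\Psi$ smoothly and invertibly.

The point $Y_*$ is not in $\wh\cO$. Neither is its image, since $\Phi$ is injective and is the identity on $\wh\cO$. So all $w_j^f$ solve the homogeneous equations near these points, and Proposition \ref{prop_local} applies to the pairs $(w_1^f,w_2^f)$. It shows that $Y_*$ is matched. Then $Y_*\in\mathcal G$, a contradiction.

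\emph{Step 3: Conclusion.} Each $\Phi_t$ is an injective local isometry from a complete manifold into a connected one. It is therefore a diffeomorphism. If $P_1$ and $P_2$ are independent of time, the time translates of $(\Phi,\Psi)$ also match the sections $w_j^f$. By uniqueness, $(\Phi,\Psi)$ is then independent of time. \qed

\appendix

\section{Two semiclassical lemmas}\label{app}

Let $X=(w_0,w,z_0,z)\in\R^{2+2n}$ and $a\in[0,1]$. For a complex covector $\Xi=(\zeta_0,\zeta,\eta_0,\eta)$, put
\[
\pi_1(\Xi)=\zeta_0-\zeta\cdot\zeta,\qquad\pi_2(\Xi)=-\eta_0+a\,\eta\cdot\eta-2(1-a)\,\eta\cdot\zeta,
\]
where the products are bilinear. Along a sequence $\hbar\to0$ we consider operators
\begin{equation}\label{eq_Q}
Q_j=\pi_j(\hbar\p_X)+R_j+\hbar R_j',\qquad j=1,2.
\end{equation}
Here $R_j$ is a quadratic form in $(\hbar\p_w,\hbar\p_z)$ with real scalar coefficients tending to $0$ in $C^\infty$. The operator $R_j'$ has order at most one in $(\hbar\p_w,\hbar\p_z)$, with matrix coefficients bounded in $C^\infty$. For $j=1$, no derivatives in $z$ occur.

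Given a real function $\varphi$ and a point $X_0$, we call $\Xi$ an \emph{obstruction} if $\re\Xi=\nabla\varphi(X_0)$, $\pi_1(\Xi)=\pi_2(\Xi)=0$, and the Hermitian form $\varphi''(X_0)$ is nonnegative on the complex span of $\pi_1'(\Xi)$ and $\pi_2'(\Xi)$. The first lemma is a form of H\"ormander's commutator argument \cite[Chapter XXVIII]{Hormander} for a pair of operators.

\begin{lem}\label{lem_defect}
Let $\varphi_\hbar\to\varphi$ in $C^\infty$ on a neighborhood $\mathcal V$ of $X_0$, with $\varphi''_{ww}(X_0)$ negative definite. Let $F=F_\hbar$ be smooth, with $Q_1F=Q_2F=0$. Assume that the $L^2$ norm of $e^{-\varphi_\hbar/\hbar}F$ is at most $1$ on $\mathcal V$, and at least $e^{-o(1)/\hbar}$ on sets shrinking to $X_0$. Then an obstruction exists.
\end{lem}

\begin{proof}
Add $|X-X_0|^4$ to the weights. This does not change the $2$-jet of $\varphi$ at $X_0$. Let $\cQ_j=e^{-\varphi_\hbar/\hbar}Q_je^{\varphi_\hbar/\hbar}$. Let $\chi$ be a cutoff with small support, equal to $1$ near $X_0$, and let $u$ be $\chi e^{-\varphi_\hbar/\hbar}F$ divided by its $L^2$ norm. With this normalization, $e^{-\varphi_\hbar/\hbar}F$ is exponentially small outside any neighborhood of $X_0$.

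The operator $\cQ_1$ is parabolic in $(w_0,w)$, with $(z_0,z)$ as parameters. Interior estimates at scale $\hbar$ show that the derivatives $(\hbar\p_{w_0})^i(\hbar\p_w)^\beta$ obey the same bounds as the function itself. Hence $\cQ_1u$ is exponentially small in $L^2$, and $\cQ_2u=f_0+\sum\hbar\p_{z_i}f_i$ with all $f_i$ exponentially small in $L^2$.

\emph{High frequencies.} We claim that, for $v$ supported near $X_0$,
\begin{equation}\label{eq_z}
\|\hbar\nabla_zv\|^2\le C\big(\hbar^{-1}\|\cQ_2v\|^2+\|\hbar\nabla_wv\|^2+\|v\|^2\big).
\end{equation}
If $a>0$, this follows by integrating by parts in $\re(\cQ_2v,v)$. Let $a=0$. Terms of the type $\hbar R_2'$ can be absorbed. So we may assume that $Q_2+\hbar\p_{z_0}$ is a real scalar operator in divergence form. Then $\cQ_2=\mathcal S+\mathcal A$, with $\mathcal S$ symmetric of order two and $\mathcal A$ antisymmetric of order one, and $\|\cQ_2v\|^2\ge([\mathcal S,\mathcal A]v,v)$. The operator $\hbar^{-1}[\mathcal S,\mathcal A]$ has order two in $(\hbar\p_w,\hbar\p_z)$, and its coefficients converge in $C^\infty$. In the limit, its part with two $z$-derivatives is $4\varphi_{w_kw_l}\hbar\p_{z_k}\hbar\p_{z_l}$. Since $\varphi''_{ww}<0$, integration by parts gives \eqref{eq_z}.

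Apply \eqref{eq_z} to $v=\chi_1(\mu^2+|\hbar D_z|^2)^{-1/2}u$, where $\mu\ge1$ and $\chi_1=1$ near $\supp\chi$. The commutator of $\cQ_2$ with this operator is $\hbar$ times an operator of order zero in $z$ and of order at most two in $\hbar\p_w$. Hence $\|\cQ_2v\|=O_\mu(\hbar)$, and
\[
\limsup_{\hbar\to0}\big\||\hbar D_z|(\mu^2+|\hbar D_z|^2)^{-1/2}u\big\|\le C/\mu .
\]
The formula for $\cQ_2u$ also shows that $(1+|\hbar D_z|^2)^{-1}\hbar\p_{z_0}u$ is bounded in $L^2$. Thus no mass of $u$ escapes to infinite semiclassical frequency. A subsequence therefore has a semiclassical defect measure $\mathfrak m$ of mass one, supported over $X_0$; see \cite[Chapter 5]{Zworski}.

\emph{The commutator.} Fix complex numbers $c_1,c_2$, and put $\pi=c_1\pi_1+c_2\pi_2$. Let $\cQ$ be $c_1\cQ_1+c_2\cQ_2$ with the terms $\hbar R_j'$ omitted. Its symbol tends to $\pi(\Xi)$, where $\Xi=\nabla\varphi(X)+i\xi$. The symbol of $\hbar^{-1}[\cQ^*,\cQ]$ tends to $-2\varphi''(\pi'(\Xi),\overline{\pi'(\Xi)})$. Let $\Theta$ quantize a scalar symbol $\theta\in C_0^\infty(T^*\mathcal V)$. Then $\|\cQ\Theta u\|=O(\hbar)$, and so
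\[
\hbar^{-1}([\cQ^*,\cQ]\Theta u,\Theta u)\le\hbar^{-1}\|\cQ\Theta u\|^2\to0.
\]
It follows that $\int|\theta\pi|^2d\mathfrak m=0$ and $\int|\theta|^2\varphi''(\pi',\overline{\pi'})\,d\mathfrak m\ge0$. Since $\theta,c_1,c_2$ are arbitrary, every point of $\supp\mathfrak m$ gives an obstruction.
\end{proof}

\begin{lem}\label{lem_levi}
There is $p\in(2,3)$, depending only on $n$, such that the function \eqref{eq_phi} has no obstruction at $X_0=(1,w_*,0,0)$ in either of the following cases:
\begin{itemize}
\item[(i)] $a=0$ and $\kappa\le1$;
\item[(ii)] $\kappa=1-1/p$ and \eqref{eq_side} holds.
\end{itemize}
\end{lem}

\begin{proof}
Let $\re\Xi=\nabla\varphi(X_0)=(|w_*|^2/8-1,\,-w_*/4,\,0,\,e_n)$ and $\pi_1(\Xi)=\pi_2(\Xi)=0$. Put $\gamma=\zeta\cdot\eta$ and $Z=a\eta_n-(1-a)\zeta_n$. The real parts of the two equations give
\begin{equation}\label{eq_char}
|\zeta|=1,\qquad a(2-|\eta|^2)=2(1-a)\re\gamma .
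\end{equation}
For complex $c$ let $\mathbf v=c\pi_1'(\Xi)+\frac12\pi_2'(\Xi)$. Using $-2\zeta-w_*=2\bar\zeta$, we compute
\[
\varphi''(\mathbf v,\bar{\mathbf v})=\kappa|Z|^2-2\re(\bar cZ)+2|c|^2-\tfrac14|2c\bar\zeta-(1-a)\eta|^2 .
\]
The minimum over $c$ is
\[
\mathcal L_\kappa=\kappa|Z|^2-\big|Z-\tfrac12(1-a)\gamma\big|^2-\tfrac14(1-a)^2|\eta|^2 .
\]
It suffices to show that $\mathcal L_\kappa<0$.

(i) For $a=0$, the relations $|\zeta|=1$ and $\re\eta_n=1$ give
\[
\mathcal L_\kappa\le\mathcal L_1=-\tfrac12|\gamma|^2-\tfrac14|\eta-\gamma\bar\zeta-2e_n|^2 .
\]
This could vanish only for $\eta=2e_n$, whereas $\re\eta=e_n$.

(ii) We first show that
\[
\mathcal L_{1/2}=-\tfrac12|Z-(1-a)\gamma|^2-\tfrac14(1-a)^2(|\eta|^2-|\gamma|^2)
\]
is negative. For $a=0$ this follows from (i). For $a=1$ it equals $-|\eta_n|^2/2$. Let $0<a<1$, put $\varepsilon=a/(1-a)$, and suppose that $\mathcal L_{1/2}=0$. Then $|\gamma|=|\eta|$, so that $\eta=\gamma\bar\zeta$, and
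\[
\varepsilon\eta_n=\zeta_n+\gamma .
\]
Multiply this equation by $\bar\gamma$ and take real parts. We get $\varepsilon|\eta|^2\ge1+|\eta|^2$, hence $\varepsilon|\eta|\ge2$. The real part of the same equation, together with \eqref{eq_char}, gives $\re\zeta_n=\varepsilon|\eta|^2/2$. Therefore $\varepsilon w_{*n}=-2\varepsilon^2|\eta|^2\le-8$. This contradicts \eqref{eq_side}, which reads $\varepsilon w_{*n}\ge-3$.

By \eqref{eq_char} and $|\eta|\ge1$ we have $a|\eta|\le4$, so $|Z|\le5$. Hence $\mathcal L_{1/2}\to-\infty$ as $|\eta|\to\infty$. The conditions on $(a,\zeta,\eta)$ define a closed set, so $\mathcal L_{1/2}\le-c_0<0$ on it. Since $\mathcal L_\kappa\le-c_0+25(\kappa-\frac12)$, any $p>2$ sufficiently close to $2$ has the required property.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Local}
\emph{The anisotropic Calder\'on problem and its linearizations from local boundary measurements}, preprint 2026, arXiv:2612.32591.

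\bibitem{BS}
Banerjee, A., Senapati, S., \emph{The Calder\'on problem for space-time fractional parabolic operators with variable coefficients}, arXiv:2205.12509.

\bibitem{BK}
Belishev, M., Kurylev, Y., \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations \textbf{17} (1992), 767--804.

\bibitem{Chien}
Chien, C. K., \emph{An inverse problem for fractional connection Laplacians}, J. Geom. Anal. \textbf{33} (2023), Paper No. 375.

\bibitem{CK}
Choulli, M., Kian, Y., \emph{Logarithmic stability in determining the time-dependent zero order coefficient in a parabolic equation from a partial Dirichlet-to-Neumann map}, J. Math. Pures Appl. \textbf{114} (2018), 235--261.

\bibitem{CO}
Choulli, M., Ouhabaz, E. M., \emph{Fractional anisotropic Calder\'on problem on complete Riemannian manifolds}, arXiv:2303.03764.

\bibitem{FGKRSU}
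Feizmohammadi, A., Ghosh, T., Krupchyk, K., R\"uland, A., Sj\"ostrand, J., Uhlmann, G., \emph{Fractional anisotropic Calder\'on problem with external data}, arXiv:2502.00710.

\bibitem{FGKU}
Feizmohammadi, A., Ghosh, T., Krupchyk, K., Uhlmann, G., \emph{Fractional anisotropic Calder\'on problem on closed Riemannian manifolds}, J. Differential Geom. \textbf{131} (2025); arXiv:2112.03480.

\bibitem{FKU}
Feizmohammadi, A., Krupchyk, K., Uhlmann, G., \emph{Fractional Calder\'on problem with a potential}, preprint 2026, arXiv:2610.06766.

\bibitem{FI}
Fursikov, A., Imanuvilov, O., \emph{Controllability of evolution equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{GSU}
Ghosh, T., Salo, M., Uhlmann, G., \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE \textbf{13} (2020), 455--475.

\bibitem{Hormander}
H\"ormander, L., \emph{The analysis of linear partial differential operators IV}, Springer, Berlin, 1985.

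\bibitem{Isakov}
Isakov, V., \emph{Completeness of products of solutions and some inverse problems for PDE}, J. Differential Equations \textbf{92} (1991), 305--316.

\bibitem{Kato}
Kato, T., \emph{Fractional powers of dissipative operators}, J. Math. Soc. Japan \textbf{13} (1961), 246--274.

\bibitem{KL}
Kurylev, Y., Lassas, M., \emph{Gelf'and inverse problem for a quadratic operator pencil}, J. Funct. Anal. \textbf{176} (2000), 247--263.

\bibitem{KOP}
Kurylev, Y., Oksanen, L., Paternain, G., \emph{Inverse problems for the connection Laplacian}, J. Differential Geom. \textbf{110} (2018), 457--494.

\bibitem{LLR}
Lai, R.-Y., Lin, Y.-H., R\"uland, A., \emph{The Calder\'on problem for a space-time fractional parabolic equation}, SIAM J. Math. Anal. \textbf{52} (2020), 2655--2688.

\bibitem{LLS}
Lassas, M., Liimatainen, T., Salo, M., \emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. \textbf{377} (2020), 19--67.

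\bibitem{LRL}
Le Rousseau, J., Lebeau, G., \emph{On Carleman estimates for elliptic and parabolic operators}, ESAIM Control Optim. Calc. Var. \textbf{18} (2012), 712--747.

\bibitem{LLU}
Lin, C.-L., Lin, Y.-H., Uhlmann, G., \emph{The Calder\'on problem for nonlocal parabolic operators: A new reduction from the nonlocal to the local}, arXiv:2308.09654.

\bibitem{Lin}
Lin, Y.-H., \emph{The fractional anisotropic Calder\'on problem for a nonlocal parabolic equation on closed Riemannian manifolds}, arXiv:2410.17750.

\bibitem{LP}
Liu, B., Purohit, A., \emph{Recovery of time-dependent coefficients for the convection-diffusion equation on conformally transversally anisotropic manifolds from partial data}, preprint 2026, arXiv:2608.04970.

\bibitem{OpenAI}
OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, \url{https://github.com/openai/math}.

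\bibitem{RS}
R\"uland, A., Salo, M., \emph{Quantitative Runge approximation and inverse problems}, Int. Math. Res. Not. (2019), no. 20, 6216--6234.

\bibitem{SS}
Saut, J.-C., Scheurer, B., \emph{Unique continuation for some evolution equations}, J. Differential Equations \textbf{66} (1987), 118--139.

\bibitem{Ylinen}
Ylinen, L., \emph{Uniqueness and nonuniqueness in the disjoint data inverse problem: a sharp spectral threshold}, preprint 2026, arXiv:2610.00871.

\bibitem{Zworski}
Zworski, M., \emph{Semiclassical analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., Providence, RI, 2012.

\end{thebibliography}

\end{document}
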